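\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\rm\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}

\title[Einstein metrics on open manifolds]{Einstein metrics on open manifolds and surgery at conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a surgery theorem for Poincar\'e--Einstein metrics. In every dimension $d\geq4$, a handle of index at most $d-2$ may be attached to a nondegenerate Poincar\'e--Einstein manifold. So may a handle of index $d-1$, once its core is replaced by a suitable punctured hyperbolic manifold. It follows that every connected noncompact smooth manifold of dimension four or five carries a complete Einstein metric. In every dimension $d\geq5$, a compact connected manifold carries a Poincar\'e--Einstein metric provided that its boundary is connected and carries the fundamental group. In particular every closed simply connected manifold of such a dimension admits a complete Einstein metric after one point is removed. Finally, a closed manifold of dimension at least three is the boundary at infinity of a Poincar\'e--Einstein manifold if and only if it is null-cobordant.
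\end{abstract}

\maketitle

\section{Introduction}

The basic question about Einstein metrics is which manifolds carry them. In dimensions two and three the condition reduces to constant curvature. Closed four-manifolds are subject to obstructions, while in higher dimensions there is neither a known obstruction nor a general existence theorem \cite{Besse}. Gover and \v Silhan \cite{GS} gave this situation as one motive for studying Einstein manifolds through conformal geometry. They pointed both to the shortage of non-existence theorems and to the reliance of existence theory on K\"ahler methods. Striking closed examples have been found recently \cite{BL,ChS,Oz}, but these live on special families of manifolds.

Here we treat the question for complete metrics on noncompact manifolds, where conformal geometry enters at infinity. In dimensions four and five we answer it in full: \emph{every connected noncompact smooth manifold carries a complete Einstein metric}. There is no assumption on the fundamental group, the orientability or the ends, and every smooth structure on $\R^4$ is included. Previously a statement of this generality was available for the inequality $\Ric<0$, by the work of Lohkamp \cite{Lo}. The corresponding statement for Einstein metrics is false in dimension three.

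The metrics are limits of \emph{Poincar\'e--Einstein} metrics. Such a metric $g$ lives on the interior of a compact manifold $Y$ of dimension $d=n+1$. It satisfies $\Ric=-ng$, and $x^2g$ extends to a $C^2$ metric on $Y$ when $x$ is a boundary defining function. Thus it is complete, and it induces a conformal structure on $\partial Y$, its conformal infinity. These metrics are the global form of the Fefferman--Graham construction \cite{FG}, on which the operators of \cite{GS} are based. Aubry and Guillarmou \cite{AG} showed that, given a Poincar\'e--Einstein filling, the conformal harmonics studied in \cite{GS} are tied to harmonic forms in the interior.

Let us recall what is known about the manifolds $Y$ that occur. There are convex cocompact hyperbolic manifolds, and there are families with symmetry or special structure, such as those of \cite{Bo,CS,LL}. The conformal infinity of a nondegenerate example may be perturbed freely \cite{GL,Bi,Lee}, and Anderson \cite{And1} developed a degree theory in dimension four. Local solutions exist on collars \cite{GSz}, while some conformal classes admit no filling on a prescribed manifold \cite{GH}. The closest antecedent of our work is the theorem of Mazzeo and Pacard \cite{MP} on boundary connected sums, that is, on handles of index one; see also \cite{BR} for the complex hyperbolic analogue. We know of no earlier theorem for handles of higher index.

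Our main technical result, Theorem \ref{main}, attaches a handle of any index at most $d-2$. It also attaches a substitute for a handle of index $d-1$, whose core is a punctured hyperbolic manifold in place of a disc. The consequences are as follows, with $d\geq4$ throughout.
\begin{itemize}
\item Every compact manifold built from handles of index at most $d-2$ carries a Poincar\'e--Einstein metric. For $d\geq5$ this covers every connected $Y$ with connected boundary for which $\pi_1(\partial Y)\to\pi_1(Y)$ is onto (Theorem \ref{compact}).
\item If the indices are at most $d-3$, the conformal infinity may be taken to have positive Yamabe constant (Theorem \ref{yamabe}).
\item A closed $n$-manifold is the boundary of a connected Poincar\'e--Einstein manifold if and only if it is null-cobordant (Theorem \ref{cob}).
\item Every connected noncompact manifold of dimension four or five carries a complete Einstein metric. So does every connected noncompact manifold, of any dimension $d\geq4$, with a Morse exhaustion function of indices at most $d-2$ (Theorem \ref{open}).
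\end{itemize}
We do not prescribe the conformal infinity, and we do not settle the case of arbitrary open manifolds of dimension $d\geq6$; Remark \ref{higher} identifies what is missing there.

The idea is this. Seen from the interior, the attaching sphere of a handle of index $k$ bounds an almost totally geodesic hyperbolic funnel of dimension $k$. Hyperbolic space, written in terms of the distance to $\HH^k$, is one member of a family of Einstein metrics on $\R^{d-k}\times\HH^k_c$, where the second factor has curvature $-c^2$. By varying $c$ slowly from $1$ to $0$ we turn the funnel into an almost flat cylinder, which can be capped with a very large disc. The error is small only pointwise, over a region of enormous volume. What allows us to remove it is a vanishing theorem for the whole family, for tensors that are merely bounded along $\HH^k_c$.

The scheme is modelled on the surgery theorem of Gromov and Lawson \cite{GrL} for positive scalar curvature. On the boundary, our necks resemble those of Ammann, Dahl and Humbert \cite{ADH}. The models belong to the cohomogeneity one theory of B\"ohm \cite{Bo}; for $d-k=2$ they are the black hole metrics used in \cite{And2,Ba,FP}. The linear estimate is proved by a limiting argument of the kind in \cite{And2,Ba}, and the slow change of metric inside a large hyperbolic ball is a device of Farrell and Jones \cite{FJ}.

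Section \ref{back} sets up the analysis, and Section \ref{models} treats the model metrics. The surgery theorem is proved in Section \ref{handles}. It is applied to compact manifolds with boundary in Section \ref{cpt}, and to open manifolds in Section \ref{opn}.

\section{Background: the Einstein operator and conformal infinity}\label{back}

Throughout $d=n+1\geq4$, manifolds are smooth, and Einstein means $\Ric=-ng$. We write $\Delta=-\nabla^*\nabla$. On symmetric $2$-tensors we use the operator $L_g=\Delta_L+2n$, where $\Delta_L$ is the Lichnerowicz Laplacian with leading term $\nabla^*\nabla$. For an Einstein metric
\[
L_gh=\nabla^*\nabla h-2\mathring Rh,\qquad (\mathring Rh)_{ij}=R_{ikjl}h^{kl},
\]
with the sign convention that $\mathring Rg=\Ric$.

\subsection{Weighted spaces}
The metrics in this section are complete, with bounds on the curvature and on each of its covariant derivatives. A \emph{weight} is a bounded positive function $\varrho$ such that $\log\varrho$ is Lipschitz. Fix $\alpha\in(0,1)$. Let $\|h\|_{C^{j,\alpha}(q)}$ be the H\"older norm of $\exp_q^*h$ on a ball of small fixed radius, and put
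\[
\|h\|_{j,\nu}=\sup_q\varrho(q)^{-\nu}\|h\|_{C^{j,\alpha}(q)},\qquad \|h\|_j=\|h\|_{j,1/2}.
\]
We write $h=O(\varrho^\nu)$ if $\|h\|_{j,\nu}$ is finite for every $j$. The interior Schauder estimates give
\begin{equation}\label{schauder}
\|h\|_{2,\nu}\leq C\bigl(\|L_gh\|_{0,\nu}+\sup\varrho^{-\nu}|h|\bigr).
\end{equation}

Let $Y$ be compact, with boundary defining function $x$. A metric $g$ on $\inte Y$ is \emph{asymptotically hyperbolic} if $g=x^{-2}\bar g+O(x)$, where $\bar g$ is a smooth metric on $Y$ with $|dx|_{\bar g}=1$ on $\partial Y$. This condition is local along the boundary. In a suitable collar it reads
\begin{equation}\label{AH}
g=x^{-2}(dx^2+\gamma_0)+O(x),
\end{equation}
where $\gamma_0$ represents the conformal infinity. We call $g$ \emph{nondegenerate} if $L_gh=0$ and $|h|\leq Cx^{1/2}$ imply $h=0$. The Poincar\'e--Einstein metrics that we construct are all asymptotically hyperbolic in this sense, and we make this part of the term.

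We need two results of Lee \cite[Theorem C, Propositions D and 5.2]{Lee}.
\begin{itemize}
\item[(L1)] If $g$ is asymptotically hyperbolic and $x^2g$ is smooth on $Y$, then $L_g$ is Fredholm of index zero between the spaces with norms $\|\cdot\|_{2,\nu}$ and $\|\cdot\|_{0,\nu}$, for $\varrho=x$ and $0<\nu<n$.
\item[(L2)] On $\HH^d$ the operator $L$ is invertible on $L^2$. For each $\eta>0$ its Green kernel is bounded by $C_\eta e^{-(n-\eta)R}$ at distance $R\geq1$.
\end{itemize}

\subsection{Limits and decay}
On $\HH^d$ we write $x$ for the height in the upper half-space model.

\begin{lemma}\label{hyp}
Let $s$ be the distance to a proper totally geodesic subspace of $\HH^d$, and let $\nu,\nu'\in(0,n)$. If $Lh=0$ and $|h|\leq Cw$, where $w=x^\nu+x^{\nu'}+(\cosh s)^{-1/2}$, then $h=0$.
\end{lemma}

\begin{proof}
Fix a point $o$, and let $A_R$ be the shell at distance between $R$ and $R+1$ from $o$. Let $\chi$ be a cutoff function that falls from $1$ to $0$ across $A_R$. Then $L(\chi h)$ is supported in $A_R$, and interior estimates bound it by $Cw$. So (L2) gives
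\[
|h(o)|\leq C_\eta e^{-(n-\eta)R}\int_{A_R}w .
\]
It suffices to show that the integral is at most $Ce^{(n-\eta_0)R}$ for some $\eta_0>0$. For this purpose the centre of the shells may be moved.

In suitable polar coordinates $x=(\cosh R-\sinh R\cos\theta)^{-1}$. Hence the integral of $x^\nu$ is at most $C(1+R)e^{\max(\nu,n-\nu)R}$. Next, $s$ is at least the distance $s'$ to a hyperplane containing the subspace. About a point of that hyperplane, $\sinh s'=\sinh R\,|\cos\theta|$. So the integral of $(\cosh s)^{-1/2}$ is at most $Ce^{(n-1/2)R}$.
\end{proof}

In particular $\HH^d$ is nondegenerate.

We say that $(E,g)$ is a \emph{limit} of pointed manifolds $(Y_j,g_j,q_j)$ if there are local diffeomorphisms $\phi_j$ into $Y_j$, defined on open sets exhausting $E$, with the following properties: $\phi_j^*g_j\to g$ smoothly on compact sets, and $q_j$ lies in the image of a fixed compact set. Suppose that the functions $\log w_j$ are uniformly Lipschitz, and that
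\begin{equation}\label{blow}
|h_j|\leq w_j,\qquad |h_j(q_j)|\geq\tfrac12w_j(q_j),\qquad \sup w_j^{-1}|L_{g_j}h_j|\to0 .
\end{equation}
After passing to a subsequence, $\phi_j^*w_j/w_j(q_j)$ converges locally uniformly to a function $w$, the \emph{limit weight}. By interior $W^{2,p}$ estimates, a further subsequence of $\phi_j^*h_j/w_j(q_j)$ converges locally in $C^1$ to a tensor $h$ with
\begin{equation}\label{limit}
L_gh=0,\qquad |h|\leq w,\qquad h\neq0 .
\end{equation}

\begin{lemma}\label{decay}
Let $\varrho$ be a weight. Suppose that every sequence of points with $\varrho(q_j)\to0$ has a subsequence with limit $\HH^d$, on which $\varrho/\varrho(q_j)$ tends to $x$. Let $0<\nu<\nu'<n$. If $|h|\leq C\varrho^\nu$ and $|L_gh|\leq C\varrho^{\nu'}$, then $|h|\leq C'\varrho^{\nu'}$.
\end{lemma}

\begin{proof}
Put $w_j=\varrho^{\nu'}+j^{-1}\varrho^\nu$ and $N_j=\sup|h|/w_j$, which is finite. If the increasing sequence $N_j$ is bounded we are done. Otherwise $h_j=h/N_j$ satisfies \eqref{blow} at some points $q_j$. Since $|h|/w_j\leq C\varrho^{\nu-\nu'}$, we have $\varrho(q_j)\to0$. The limit weight is at most $x^\nu+x^{\nu'}$, so \eqref{limit} contradicts Lemma \ref{hyp}.
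\end{proof}

The hypothesis holds for any asymptotically hyperbolic metric, with $\varrho=x$.

\subsection{Correcting an approximate solution}

\begin{proposition}\label{perturb}
Let $g$ be asymptotically hyperbolic, and let $\varrho$ be a weight comparable to a defining function. Suppose that $\|h\|_2\leq\Lambda\|L_gh\|_0$ whenever $\|h\|_2<\infty$, and that $\|\Ric_g+ng\|_0<\eta$. If $\eta$ is small enough, there is a nondegenerate Poincar\'e--Einstein metric $g'$ with the same conformal infinity and with $\|g'-g\|_2\leq C\eta$. The constant $C$ and the threshold for $\eta$ depend only on $\Lambda$, the curvature bounds, $\sup\varrho$, and the Lipschitz constant of $\log\varrho$.
\end{proposition}

\begin{proof}
In the collar \eqref{AH} let $g_0=x^{-2}(dx^2+\gamma_0-x^2P)$, where $P$ is the Schouten tensor of $\gamma_0$. Then $\Ric_{g_0}+ng_0=O(x^3)$ \cite{FG}. Since $g-g_0=O(x)$, we may replace $g$ by $g_0$ on a very thin collar, using a cutoff, with arbitrarily small change in any one of the norms $\|\cdot\|_j$. So, doubling $\Lambda$, we may assume that $g=g_0$ near $\partial Y$. By (L1), $L_g$ is now invertible, with inverse of norm at most $\Lambda$.

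For $g'=g+h$ put $\Xi^k=g'^{ij}(\Gamma'^k_{ij}-\Gamma^k_{ij})$, and
\[
\Phi(h)=\Ric_{g'}+ng'-\tfrac12\mathcal L_\Xi g'=\Ric_g+ng+\tfrac12L_gh+N(h).
\]
As $\varrho$ is bounded, for small $h$ and $\tilde h$ we have
\[
\|N(h)-N(\tilde h)\|_0\leq C(\|h\|_2+\|\tilde h\|_2)\|h-\tilde h\|_2 .
\]
The contraction principle gives a solution of $\Phi(h)=0$ with $\|h\|_2\leq C\eta$. The equation is elliptic, so $h$ is smooth and $h=O(x^{1/2})$. The Bianchi identity for $g'$ gives $\nabla^*\nabla\Xi-\Ric_{g'}(\Xi)=0$. Since $\Ric_{g'}<0$ and $|\Xi|\to0$ at infinity, the maximum principle yields $\Xi=0$. Thus $g'$ is Einstein.

If $h=O(x^\nu)$ then $L_gh=O(x^{\min(2\nu,3)})$. Repeated use of Lemma \ref{decay} and the Schauder estimates gives $h=O(x^{5/2})$. So $g'$ is asymptotically hyperbolic and $x^2g'$ is $C^2$ on $Y$. Finally $\|(L_{g'}-L_g)\tilde h\|_0\leq C\eta\|\tilde h\|_2$. Together with \eqref{schauder}, this shows that $g'$ is nondegenerate.
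\end{proof}

\section{Model metrics: curvature and a vanishing theorem}\label{models}

Fix $p\geq1$ and $k\geq2$ with $p+k=n$. For $c\in[0,1]$ let $(\HH^k_c,\gamma_c)$ be the simply connected space of curvature $-c^2$. On $E_c=\R^{p+1}\times\HH^k_c$, with radial coordinate $s$ on the first factor, consider
\begin{equation}\label{Ec}
ds^2+a(s)^2g_{S^p}+b(s)^2\gamma_c .
\end{equation}
Put $A=a'/a$, $B=b'/b$ and $V=a^pb^k$. The Einstein equations are
\begin{equation}\label{ode}
\begin{gathered}
(VA)'=V\bigl(n+(p-1)a^{-2}\bigr),\qquad (VB)'=V\bigl(n-(k-1)c^2b^{-2}\bigr),\\
p\,a''/a+k\,b''/b=n .
\end{gathered}
\end{equation}
We require $a$ to be odd and $b$ to be even, with $a'(0)=b(0)=1$. This is the standard singular initial value problem for cohomogeneity one Einstein metrics \cite{Bo,EW}. Near $s=0$ it has a unique solution $(a_c,b_c)$, a convergent power series in $s$ that depends smoothly on $c$. For $c=1$ the solution is $(\sinh s,\cosh s)$, and $E_1=\HH^d$.

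The curvature operator of \eqref{Ec} is diagonal on the coordinate planes of an adapted orthonormal frame. Write the sectional curvatures as $-1+W_{ij}$, and label the three kinds of direction by $s$, $a$, $b$. Put
\[
u=b''/b-1,\qquad v=AB-1,\qquad \mu=1-B^2-c^2b^{-2}.
\]
Then $W_{sb}=-u$, $W_{ab}=-v$ and $W_{bb}=\mu$. The Einstein equations say that each row of $(W_{ij})_{i\neq j}$ has sum zero, that is,
\begin{equation}\label{weyl}
W_{sa}=\frac{ku}p,\qquad (p-1)W_{aa}=k\Bigl(v-\frac up\Bigr),\qquad u+pv=(k-1)\mu .
\end{equation}
When $p=1$ the middle equation is to be read as $u=v$.

\begin{lemma}\label{signs}
The solution exists for all $s\geq0$, and
\[
0\leq u\leq v,\qquad 0\leq\mu\leq1,\qquad a\leq\sinh s,\qquad b\geq\cosh s .
\]
Moreover $e^{-s}a$ and $e^{-s}b$ tend to smooth positive functions $a_\infty(c)$ and $b_\infty(c)$. The errors, and all their derivatives in $s$ and $c$, are bounded by multiples of $e^{-2s}$, uniformly in $c\in[0,1]$.
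\end{lemma}

\begin{proof}
The second equation in \eqref{ode} shows that $B>0$ for as long as $b\geq1$, and hence for all $s>0$ in the interval of existence. Subtracting it from the first gives $A\geq B$.

Differentiating the definitions, and using $a''/a=1-ku/p$ and \eqref{weyl}, we find
\begin{equation}\label{uv}
\begin{aligned}
\mu'&=-2B(u+\mu),\\
v'&=(A-kB/p)u-(A+B)v,\\
u'&=-(pA+kB)u+p(A-B)v .
\end{aligned}
\end{equation}
For $\xi=v-u$ and $\zeta=ku+pv$, the last two equations give
\[
(a^{p+1}\xi)'=(1-1/p)\,B\,a^{p+1}\zeta,\qquad (b^{k+1}\zeta)'=p(k-1)\,A\,b^{k+1}\xi .
\]
At $s=0$ we have $u=v=(k-1)(1-c^2)/(p+1)$. If $c=1$ then $u=v=0$ identically. If $c<1$ then $\zeta(0)>0$. While $\zeta>0$, the first identity gives $\xi\geq0$, and the second shows that $b^{k+1}\zeta$ does not decrease. So $\zeta>0$ and $\xi\geq0$ throughout, whence $nv=\zeta+k\xi\geq0$. Now $(Vu)'=pV(A-B)v\geq0$, so $u\geq0$.

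By \eqref{weyl}, $\mu\geq0$, and then \eqref{uv} gives $\mu\leq b^{-2}$. Also $a''\leq a$ and $b''\geq b$, so $a\leq\sinh s$ and $b\geq\cosh s$. We obtain
\[
0\leq1-B^2\leq2b^{-2},\qquad 0\leq AB-1\leq(k-1)b^{-2}.
\]
This gives existence for all $s$. It also bounds $|A-1|+|B-1|$ by $Ce^{-2s}$ for $s\geq1$, uniformly in $c$.

The first two equations of \eqref{ode} form a system for $A$ and $B$ whose remaining terms are multiples of $a^{-2}$ and $b^{-2}$. Its linearisation at $A=B=1$ has eigenvalues $-n$ and $-2n$, which are less than $-2$. Differentiating the system, we see inductively that the $c$-derivatives of $\log a$ and $\log b$ are bounded, and that all derivatives of $A$ and $B$ are bounded by multiples of $e^{-2s}$. Integration in $s$ completes the proof.
\end{proof}

We extend the notation to two extreme cases. If $k=1$, we put $E_c=\HH^d$ for all $c$. If $p=0$, we use only $c=1$, and write $E_1=\HH^d$ as $ds^2+\cosh^2\!s\,\gamma_1$ with $s\in\R$. In both cases $a=\sinh s$ and $b=\cosh s$.

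The following is the key to the construction. It assumes no decay along $\HH^k_c$.

\begin{proposition}\label{vanish}
On any of the spaces $E_c$, if $Lh=0$ and $|h|\leq Cb^{-1/2}$, then $h=0$.
\end{proposition}

\begin{proof}
The two extreme cases are covered by Lemma \ref{hyp}, so assume $p\geq1$ and $k\geq2$. By Lemma \ref{signs}, Lemma \ref{decay} applies with $\varrho=1/b$. Since $k\leq n-1$, it gives $|h|\leq Cb^{-k-1/2}$.

We first estimate the curvature term, following Fujitani (see \cite[Chapter 12]{Besse}). By \eqref{weyl} and Lemma \ref{signs}, every $W_{ij}$ is at least $-v$. As the row sums vanish,
\begin{align*}
\langle\mathring Rh,h\rangle&=|h|^2-(\tr h)^2-\sum_{i\neq j}W_{ij}\Bigl(\tfrac12(h_{ii}-h_{jj})^2+h_{ij}^2\Bigr)\\
&\leq\bigl(1+(n+1)v\bigr)|h|^2 .
\end{align*}
Put $U=2+2(n+1)v$. Kato's inequality gives $\Delta|h|\geq-U|h|$ wherever $h\neq0$.

Next let $w=b^{-k}$. By \eqref{ode}, $\Delta\log b=n-(k-1)c^2b^{-2}$, and therefore
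\[
-\frac{\Delta w}w=k\,\Delta\log b-k^2B^2=kp+k^2\mu+kc^2b^{-2}.
\]
We claim that this is at least $U$. If $p=1$, then $v=(k-1)\mu/2$ and $n+1=k+2$, so
\[
U=2+(k-2)\mu+k^2\mu\leq k+k^2\mu .
\]
If $p\geq2$, then $v\leq(k-1)\mu/p$ and $(n+1)/p\leq(k+3)/2$, so
\[
U\leq2+(2k-3)\mu+k^2\mu\leq2k-1+k^2\mu\leq kp+k^2\mu .
\]
This proves the claim. Hence $f=|h|/w$ satisfies $\dv(w^2\nabla f)\geq0$ wherever it is positive.

The function $f$ is bounded, and tends to zero uniformly as $s\to\infty$. Suppose $\sup f>0$. Translate $h$ by isometries of $\HH^k_c$ along a maximising sequence, and pass to a limit. We obtain a solution with the same bounds for which $f$ attains a positive maximum. By the strong maximum principle $f$ is then constant, which contradicts its decay in $s$.
\end{proof}

\section{Poincar\'e--Einstein manifolds: attaching handles}\label{handles}

Let $K$ be a compact $k$-manifold with boundary $S$, and put $m=d-k$. An embedding $S\times D^m\to\partial Y$ determines the manifold
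\[
Y'=Y\cup(K\times D^m),
\]
with corners rounded. For $K=D^k$ this is the attachment of a handle of index $k$. If $\Sigma$ is a closed hyperbolic $n$-manifold, we write $\Sigma^\circ$ for the complement of a small open geodesic ball. We identify $\partial\Sigma^\circ$ with $S^{n-1}$ by polar coordinates.

\begin{theorem}\label{main}
Let $Y$ be a compact $d$-manifold, not necessarily connected, with a nondegenerate Poincar\'e--Einstein metric $g$. Let $1\leq k\leq d-1$, and fix an embedding $S^{k-1}\times D^{d-k}\to\partial Y$.
\begin{itemize}
\item[(a)] If $k\leq d-2$, then $Y'=Y\cup(D^k\times D^{d-k})$ carries a nondegenerate Poincar\'e--Einstein metric $g'$.
\item[(b)] If $k=d-1$, there is a number $R$ with the following property. For every closed hyperbolic $n$-manifold $\Sigma$ containing an embedded ball of radius $R$, punctured at the centre of that ball, $Y'=Y\cup(\Sigma^\circ\times D^1)$ carries a nondegenerate Poincar\'e--Einstein metric $g'$.
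\end{itemize}
Given a compact set in $\inte Y$ and an integer $j$, we may take $g'$ as close to $g$ as we wish in $C^j$ on that set. In {\rm(b)} the number $R$ then depends on these choices.
\end{theorem}

The proof occupies the rest of this section. We put $S=S^{k-1}$ and $p=m-1$, and let $K$ be $D^k$ or $\Sigma^\circ$ respectively. The construction depends on a small parameter $\ep$. All constants are independent of $\ep$ and of $\Sigma$.

\subsection{The approximate solution}
Write $g$ as in \eqref{AH}, and let $\gamma_S$ be the metric induced by $\gamma_0$ on $S$. After an isotopy, the attaching map is given by the normal exponential map and an orthonormal framing. So near $S$ we have coordinates $y\in\R^m$ on $\partial Y$, with
\[
\gamma_0=\gamma_{\rm pr}+O(|y|),\qquad \gamma_{\rm pr}=|dy|^2+\gamma_S .
\]
Put $r=(x^2+|y|^2)^{1/2}$, and define $s$ and $t$ by
\[
x=r/\cosh s,\qquad |y|=r\tanh s,\qquad r=\ep e^{-t}.
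\]
When $m=1$ we give $s$ the sign of $y$, and omit the terms in $g_{S^p}$ below. The metric $g_{\rm pr}=x^{-2}(dx^2+\gamma_{\rm pr})$ becomes
\begin{equation}\label{polar}
g_{\rm pr}=ds^2+\sinh^2\!s\;g_{S^p}+\cosh^2\!s\,\bigl(dt^2+\ep^{-2}e^{2t}\gamma_S\bigr).
\end{equation}
The interior of $Y'$ is obtained from $\inte Y$ by removing $\{r<\ep\}$ and gluing in $\R^m\times K$ along $\{r=\ep\}=\R^m\times S$. We call $\R^m\times K$ the \emph{handle}, and use $t\geq0$ as a collar coordinate on $K$.

We now define a metric $\gamma$ and a function $c$ on $K$.

\emph{Case} (a). Fix a smooth $c_0:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $0\leq t\leq3/\ep$ put
\[
c=c_0(\ep t),\qquad f(t)=\ep^{-1}\exp\int_0^tc,\qquad \gamma=dt^2+f(t)^2\gamma_S .
\]
For $t\geq2/\ep$ this is a cylinder, with $f$ equal to a constant $F\geq1/\ep$. Fix a metric $\gamma_K$ on $D^k$ that is a product near the boundary, with boundary metric $\gamma_S$. Cap the cylinder with $(D^k,F^2\gamma_K)$, and put $c=0$ on the cap.

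\emph{Case} (b). Put $c=1$. Fix a smooth path of metrics $\gamma_S(\tau)$ on $S$, equal to $\gamma_S$ for $\tau\leq1$ and to the unit round metric for $\tau\geq2$. For $0\leq t\leq3/\ep$ put
\[
\gamma=dt^2+\ep^{-2}e^{2t}\gamma_S(\ep t).
\]
With $\rho=t+\log(2/\ep)$ we have $\ep^{-1}e^t=\frac12e^\rho$. Over the next unit interval of $t$, interpolate from $\frac12e^\rho$ to $\sinh\rho$. The metric is then hyperbolic, in polar coordinates with radius $\rho$. Set $R=3/\ep+\log(2/\ep)+2$, and continue $\gamma$ as the hyperbolic metric on the complement of the ball of radius $R-1$ in $\Sigma$.

In both cases we have the following property.
\begin{itemize}
\item[$(*)$] The form $dc$, and the difference between the curvature tensor of $\gamma$ and that of constant curvature $-c^2$, are bounded by multiples of $\ep$. So is each of their covariant derivatives.
\end{itemize}
Indeed the cross-sections have been scaled up by a factor of at least $1/\ep$, and their second fundamental form is $c$ times the metric, up to an error of order $\ep$. Also $dc/dt$ is of order $\ep$.

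Let $\chi$ be a cutoff function, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
\begin{equation}\label{geps}
g_\ep=\begin{cases}
g&\text{outside the handle and }\{r\leq2\ep\},\\
g_{\rm pr}+\chi(r/\ep)(g-g_{\rm pr})&\text{on }\{\ep\leq r\leq2\ep\},\\
ds^2+a_c(s)^2g_{S^p}+b_c(s)^2\gamma&\text{on the handle}.
\end{cases}
\end{equation}
By \eqref{polar}, the last expression is $g_{\rm pr}$ for $0\leq t\leq1/\ep$. So $g_\ep$ is smooth. It is asymptotically hyperbolic by Lemma \ref{signs}, with $e^{-|s|}$ as defining function on the handle. Its curvature bounds are uniform.

As weight we take
\[
\varrho=x\ \text{ off the handle},\qquad \varrho=\ep/b_c(s)\ \text{ on the handle}.
\]
The two expressions agree on $\{r=\ep\}$. The function $\varrho$ is uniformly bounded, and $\log\varrho$ is uniformly Lipschitz. For each fixed $\ep$ and $\Sigma$, it is comparable to a defining function for $\partial Y'$.

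\begin{lemma}\label{error}
We have $\|\Ric_{g_\ep}+ng_\ep\|_0\leq C\ep^{1/2}$.
\end{lemma}

\begin{proof}
The error is supported where $\varrho\leq2\ep$. So it suffices to bound it, and its first derivative, by $C\varrho$.

On the handle, the error would vanish if $c$ were constant and $\gamma$ had curvature $-c^2$. Each remaining term is of one of two kinds. The first is $\Ric_\gamma+(k-1)c^2\gamma$, whose $g_\ep$-norm carries a factor $b^{-2}$. The second contains a derivative of $c$ along $K$, which carries a factor $b^{-1}$, multiplied by quantities that are bounded by Lemma \ref{signs}. By $(*)$ the error and its derivative are at most $C\ep/b=C\varrho$.

On $\{\ep\leq r\leq2\ep\}$ we have $g_\ep=x^{-2}(dx^2+\gamma')+O(x)$, where
\[
\gamma'=\gamma_{\rm pr}+\chi(r/\ep)(\gamma_0-\gamma_{\rm pr}).
\]
For $j\geq1$, the coordinate derivatives of $\gamma'$ of order $j$ are at most $C_j\ep^{1-j}$. Freezing the coefficients of $\gamma'$ at a point of height $x$ gives a hyperbolic metric. On a ball of fixed $g_\ep$-radius about that point, it differs from $g_\ep$ by at most $C_jx$ in $C^j$, because $x^j\ep^{1-j}\leq2^{j-1}x$. So here too the error and its derivative are at most $Cx=C\varrho$.
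\end{proof}

\subsection{The uniform estimate}

\begin{lemma}\label{uniform}
There is a constant $\Lambda$ such that, for all small $\ep$ and all admissible $\Sigma$, we have $\|h\|_2\leq\Lambda\|L_{g_\ep}h\|_0$ whenever $\|h\|_2<\infty$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{schauder} there are $\ep_j\to0$, manifolds $\Sigma_j$ in case (b), tensors $h_j$ and points $q_j$ satisfying \eqref{blow} with $w_j=\varrho^{1/2}$. We identify the possible limits, passing to subsequences without comment.

\emph{Case 1: $q_j$ lies in the handle, over a point of $K$ whose $\gamma$-distance from $\partial K$ tends to infinity.} Let $c$ be the limit of the values $c(q_j)$. Pull back by the exponential map of $\gamma$ at these points. By $(*)$, the metrics $\gamma$ converge to that of $\HH^k_c$, and the functions $c$ converge to this constant, smoothly on compact sets.

If $s(q_j)$ is bounded, the limit is $E_c$, and the limit weight is a multiple of $b^{-1/2}$. Then \eqref{limit} contradicts Proposition \ref{vanish}. If $|s(q_j)|\to\infty$, then by Lemma \ref{signs} the limit is $\HH^d$, with limit weight $x^{1/2}$. This contradicts Lemma \ref{hyp}.

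In the remaining cases, identify the part $0\leq t\leq1/\ep$ of the handle with the region $\ep e^{-1/\ep}\leq r\leq\ep$ of $Y$. Then $q_j\in Y$, and $q_j$ lies outside $\{r<\ep_j/C\}$ for some $C$. For large $j$, any ball of fixed radius about $q_j$ lies outside $\{r<\ep e^{-1/\ep}\}$. On this region $g_\ep-g$ is of order $\ep$, with all derivatives. Also $\varrho=x\max(1,\ep/r)$ near $S$, and $\varrho=x$ elsewhere.

\emph{Case 2: $q_j$ remains in a compact subset of $\inte Y$.} The limit is $(\inte Y,g)$, and the limit weight is a multiple of $x^{1/2}$. This contradicts the nondegeneracy of $g$.

\emph{Case 3: $x(q_j)\to0$.} Rescaling coordinates by $x(q_j)$ gives the limit $\HH^d$. Suppose first that $q_j$ stays away from $S$, or that $r/x\to\infty$ at $q_j$. Then the ratio of $\varrho/x$ to its value at $q_j$ tends to $1$ on balls of fixed radius, so the limit weight is $x^{1/2}$.

Suppose instead that $r/x$ is bounded at $q_j$. Then $\ep_j\leq Cx(q_j)$, and so
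\[
\frac{\varrho}{\varrho(q_j)}\leq\frac{x}{x(q_j)}+C\,\frac xr .
\]
The function $x/r$ converges to $1/\cosh s$, where $|s|$ is the distance to a totally geodesic $\HH^k$. So the limit weight is at most $C(x^{1/2}+(\cosh s)^{-1/2})$. Either way we contradict Lemma \ref{hyp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{error} and \ref{uniform}, Proposition \ref{perturb} applies to $g_\ep$ for small $\ep$. It gives a nondegenerate Poincar\'e--Einstein metric $g'$ on $Y'$ with $\|g'-g_\ep\|_2\leq C\ep^{1/2}$. Near a given compact subset of $\inte Y$ we have $g_\ep=g$ for small $\ep$. There $h=g'-g$ is a small solution of the elliptic equation $\Phi(h)=0$, and $\Phi(0)=0$. So $h\to0$ in every $C^j$ on that set as $\ep\to0$.
\end{proof}

\section{Compact manifolds with boundary}\label{cpt}

We use Wall's theorem on geometric connectivity \cite{Wall}. If $Y^d$ is compact and $(Y,\partial Y)$ is $l$-connected, with $l\leq d-4$, then $Y$ has a handle decomposition on $\partial Y$ with no handles of index at most $l$. Turned upside down, this is a decomposition of $Y$ into handles of index at most $d-l-1$.

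\begin{theorem}\label{compact}
Let $Y$ be a compact manifold of dimension $d\geq4$ that is built from handles of index at most $d-2$. Then $Y$ carries a nondegenerate Poincar\'e--Einstein metric. This applies in particular if $d\geq5$, both $Y$ and $\partial Y$ are connected and nonempty, and $\pi_1(\partial Y)\to\pi_1(Y)$ is onto.
\end{theorem}

\begin{proof}
Give each $0$-handle the hyperbolic metric, and attach the other handles one at a time by Theorem \ref{main}(a). The last assertion follows from Wall's theorem with $l=1$.
\end{proof}

Removing an open ball from a closed manifold, we obtain the following.

\begin{corollary}
Every closed simply connected manifold of dimension at least five admits a complete Einstein metric on the complement of a point.
\end{corollary}

Witten and Yau \cite{WY} showed that the conditions on $\partial Y$ in Theorem \ref{compact} are necessary when the conformal infinity has positive Yamabe constant. The construction preserves this positivity in the usual range of codimensions.

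\begin{theorem}\label{yamabe}
If $Y^d$ is built from handles of index at most $d-3$, the metric in Theorem \ref{compact} may be chosen with conformal infinity of positive Yamabe constant. In particular, every closed simply connected manifold of dimension $n\geq5$ that is a spin boundary is the boundary of such a Poincar\'e--Einstein manifold.
\end{theorem}

\begin{proof}
We show that positivity is preserved in Theorem \ref{main}(a) when $p=m-1\geq2$. The Yamabe constant is positive exactly when the conformally invariant form
\[
\cQ(\phi)=\int|d\phi|^2+\frac{n-2}{4(n-1)}\operatorname{Sc}\,\phi^2
\]
is positive definite. The metrics $g'$ and $g_\ep$ have the same conformal infinity.

Call the part of $\partial Y'$ consisting of $\{\ep\leq r\leq r_0\}$ and the handle the \emph{neck}. On it we use the representative that equals $r^{-2}(x^2g_\ep)|_{T\partial Y}$ off the handle, and $g_{S^p}+(b_\infty/a_\infty)^2\gamma$ on the handle. Let $\lambda=c\,a_\infty/b_\infty$ on the handle, and $\lambda=1$ off it. By Lemma \ref{signs}, $0\leq\lambda\leq1$. Let $T$ be the unit vector field in the direction of increasing $t$, and put $Z=\frac{k-1}2\lambda T$, extended by zero over the cap. Up to errors that tend to zero with $r_0$ and $\ep$,
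\[
\operatorname{Sc}=p(p-1)-k(k-1)\lambda^2,\qquad \dv Z-|Z|^2=\tfrac14(k-1)^2\lambda^2 .
\]
For $\phi$ supported in the neck, expanding $\int|d\phi+\phi Z|^2\geq0$ gives
\[
\cQ(\phi)\geq\int\Bigl(\frac{n-2}{4(n-1)}\operatorname{Sc}+\dv Z-|Z|^2\Bigr)\phi^2 .
\]
Apart from the errors, the coefficient is affine in $\lambda^2$. It is positive at $\lambda=0$, and equals $(p-1)^2/4$ at $\lambda=1$. So, for small fixed $r_0$ and some $\sigma>0$,
\begin{equation}\label{neck}
\cQ(\phi)\geq\sigma\int_{\rm neck}\phi^2 .
\end{equation}

After decreasing $\sigma$, the inequality \eqref{neck} also holds for $\phi$ supported in the unchanged part of the boundary, outside $\{r\leq2\ep\}$ and the handle. Indeed, in the metric $\gamma_0$ the integral is $\int_{r\leq r_0}r^{-2}\phi^2$. Hardy's inequality in codimension $m\geq3$ bounds this by the square of the $H^1$ norm, which is controlled by $\cQ$ by hypothesis.

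Choose a function $\vartheta$ of $r$ that rises from $0$ at some radius $r_1$ to $\pi/2$ at $r_0$, with $|d\vartheta|^2\leq\sigma/2$ in the neck metric. This is possible if $r_1$ is small enough. Extend $\vartheta$ by constants, and take $2\ep<r_1$. Then
\[
\cQ(\phi)=\cQ(\phi\cos\vartheta)+\cQ(\phi\sin\vartheta)-\int|d\vartheta|^2\phi^2\geq\frac\sigma2\int_{\rm neck}\phi^2 .
\]
If $\phi\neq0$ vanishes on the neck, then $\cQ(\phi)>0$ by hypothesis. So $\cQ$ is positive definite.

For the last assertion, surgery makes the spin null-cobordism $2$-connected, and Wall's theorem applies with $l=2$.
\end{proof}

Part (b) of Theorem \ref{main} lets us determine exactly which manifolds occur at infinity.

\begin{theorem}\label{cob}
Let $N$ be a nonempty closed manifold of dimension $n\geq3$, not necessarily connected or orientable. Then $N$ is the boundary of a connected Poincar\'e--Einstein manifold if and only if it is null-cobordant.
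\end{theorem}

\begin{proof}
Necessity is clear. For the converse, we first note that for each $R$ there is a closed connected hyperbolic $n$-manifold $\Sigma$ that contains an embedded ball of radius $R$ and is an oriented boundary. By \cite{Mi} there is a closed orientable hyperbolic $n$-manifold with $b_1>0$, and hence with a connected double cover. By residual finiteness, a further finite cover $\Sigma$ has injectivity radius greater than $R$. Its Stiefel--Whitney numbers vanish because the degree is even. Its Pontryagin numbers vanish because it is conformally flat. So it bounds.

Such a $\Sigma$ can be converted into $S^n$ by the surgeries associated with handles of index between $1$ and $d-2$. To see this, build a connected oriented null-cobordism on $\Sigma$, with no $0$-handles and one $d$-handle. Once the handles of index at most $d-2$ are attached, the new boundary is $S^n$ or a connected sum of copies of $S^1\times S^{n-1}$. Attaching $2$-handles along the circle factors turns it into $S^n$. All of these surgeries can be made to avoid a ball, so they convert $\Sigma^\circ$ into $D^n$.

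Now write $N=\partial Y_0$, where $Y_0$ is connected and has handles of index at most $d-1$. Attach those of index at most $d-2$ by Theorem \ref{main}(a). Replace each of the others by $\Sigma^\circ\times D^1$, with $\Sigma$ as above, using Theorem \ref{main}(b). The resulting boundary is $N$ with some discs replaced by manifolds $\Sigma^\circ$. Further applications of Theorem \ref{main}(a) convert these back into discs.
\end{proof}

For example, every closed three-manifold occurs.

\section{Open manifolds}\label{opn}

To exhaust a given open manifold we need the cores $\Sigma^\circ$ to lie inside it. They will be placed inside the handles that they replace.

\subsection{Hyperbolic hypersurfaces}

\begin{lemma}\label{embed}
Let $n\in\{3,4\}$ and $R>0$. There is a closed connected hyperbolic $n$-manifold that contains an embedded ball of radius $R$, and that embeds smoothly in $\R^{n+1}$.
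\end{lemma}

\begin{proof}
The space $\HH^n$ is tiled by right-angled dodecahedra if $n=3$, and by right-angled $120$-cells if $n=4$. Fix a closed ball of radius $R$ centred inside a tile. Only finitely many hyperplanes of the tiling meet it. The union of a right-angled polytope with its reflection in a facet is again a right-angled polytope. Starting from the tile, double in this way whenever the hyperplane of some facet meets the ball. Each step makes one more of the finitely many hyperplanes pass through the interior, so the process stops. We obtain a compact right-angled polytope $P$ whose interior contains the ball.

Let $P$ be the intersection of the closed half-spaces $H_1,\dots,H_l$, one for each facet. Let $M_0$ be an open neighbourhood of $P$, so small that two of the hyperplanes $\partial H_i$ meet in it only if their facets are adjacent. We define hyperbolic manifolds $M_i$, with folding maps to $M_0$, by induction. Let $N_i\subset M_{i-1}$ be the preimage of $H_i$. In $M_0$ the hyperplane $\partial H_i$ meets the earlier ones orthogonally, so $N_i$ is a closed domain with smooth totally geodesic boundary. Let $M_i$ be its double. Then $\Sigma=M_l$ consists of $2^l$ copies of $P$. It is closed and connected, and it contains the ball.

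Choose a smooth function $\psi$ on $M_{i-1}$, with $0$ as a regular value, such that $N_i=\{\psi\geq0\}$. The double $M_i$ is diffeomorphic to the two-sided hypersurface
\[
\{(z,\tau):\tau^2=\psi(z)\}\subset M_{i-1}\times\R .
\]
A tubular neighbourhood gives an embedding $M_i\times\R\to M_{i-1}\times\R$. Composing these, we embed $\Sigma\times\R$ in $M_0\times\R\subset\R^{n+1}$.
\end{proof}

\subsection{The main result}

Let $X$ be a connected noncompact $d$-manifold without boundary. Call a compact connected submanifold $Y\subset X$ of codimension zero \emph{full} if $X\setminus\inte Y$ has no compact component. Every compact set lies in the interior of a full submanifold, since compact complementary components can be filled in.

\begin{proposition}\label{engulf}
Let $d\in\{4,5\}$. Suppose that $Y\subset X$ is full and carries a nondegenerate Poincar\'e--Einstein metric $g$. Let $C\subset X$ be compact. Then there is a full $Y'$, containing $Y\cup C$ in its interior, that carries a nondegenerate Poincar\'e--Einstein metric $g'$. On a given compact subset of $\inte Y$, we may take $g'$ arbitrarily close to $g$ in any $C^j$.
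\end{proposition}

\begin{proof}
Choose a full $Z$ containing $Y\cup C$ in its interior. Each component of $Z\setminus\inte Y$ meets both $\partial Y$ and $\partial Z$. So $Z$ is obtained from $Y$ by attaching handles of index between $1$ and $d-1$, in increasing order of index. Attach those of index at most $d-2$ by Theorem \ref{main}(a).

The remaining handles are disjoint copies of $H=D^n\times[-1,1]$, attached along $S^{n-1}\times[-1,1]$. Their faces $D^n\times\{\pm1\}$ lie in $\partial Z$. We treat them in turn.

Theorem \ref{main}(b) provides a number $R$, and Lemma \ref{embed} then provides $\Sigma\subset S^d$. By the disc theorem we may assume that a small ball of $\Sigma$, with its polar coordinates, is the equatorial disc of a round ball in $S^d$ that meets $\Sigma$ nowhere else. Identify the complement of this round ball with $H$. We obtain a proper embedding $\Sigma^\circ\subset H$ with boundary $S^{n-1}\times\{0\}$. By Theorem \ref{main}(b) we may attach its neighbourhood $\Sigma^\circ\times D^1$.

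Since $\Sigma$ is connected, the rest of $H$ has two components $U_\pm$. Each is a connected cobordism from a copy of $\Sigma^\circ$ to the face $D^n\times\{\pm1\}$, and is a product along its side. Decompose $U_\pm$ into handles of index between $1$ and $d-1$. Attach those of index at most $d-2$, again by Theorem \ref{main}(a). What is left of $H$ is a tubular neighbourhood of the co-cores of the handles of index $d-1$. These co-cores are finitely many disjoint arcs, and each has both ends on the same face of $H$.

After doing this for every $H$, we have a nondegenerate Poincar\'e--Einstein metric on $Z$ with these tubes removed. As $H$ is a ball, each arc is homotopic in $H$, with its ends fixed, to an arc as close as we like to the face containing those ends. In dimension $d\geq4$ a generic homotopy of a compact $1$-manifold is an isotopy. So an ambient isotopy, supported in the handles $H$, moves all the arcs into an arbitrarily thin collar of $\partial Z$ and makes the tubes arbitrarily thin.

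Let $Y'$ be the complement in $Z$ of the moved tubes, and transport the metric to it. The isotopy is the identity on $Y$. The interior of $Y'$ contains $Y\cup C$ if the collar is thin enough. Finally $Y'$ is full, because each tube opens into $X\setminus Z$. Only finitely many handles were attached, so the approximation statement follows from that in Theorem \ref{main}.
\end{proof}

\begin{theorem}\label{open}
Let $X$ be a connected noncompact smooth manifold without boundary, of dimension $d\geq4$. Suppose that either
\begin{itemize}
\item[(i)] $d=4$ or $d=5$; or
\item[(ii)] $X$ has a proper Morse function, bounded below, whose critical points have index at most $d-2$.
\end{itemize}
Then $X$ carries a complete Riemannian metric with $\Ric=-(d-1)g$.
\end{theorem}

\begin{proof}
Fix a point $o\in X$ and a background metric. We construct inductively an exhaustion $Y_i\subset\inte Y_{i+1}$ of $X$ by compact connected submanifolds containing $o$ in their interiors, with nondegenerate Poincar\'e--Einstein metrics $g_i$.

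In case (i), let $Y_1$ be a ball with the hyperbolic metric. Apply Proposition \ref{engulf} repeatedly, with $C$ running through a compact exhaustion of $X$. In case (ii), let the $Y_i$ be the components containing $o$ of an exhausting sequence of regular sublevel sets. Use Theorem \ref{compact} for $Y_1$, and Theorem \ref{main}(a) thereafter, giving any new $0$-handles the hyperbolic metric.

Having found $g_i$, choose a compact set $C_i\subset\inte Y_i$ that contains $Y_{i-1}$ and the closed $g_i$-ball of radius $i$ about $o$. This is possible because $g_i$ is complete. Choose $g_{i+1}$ so that, on $C_i$,
\[
\|g_{i+1}-g_i\|_{C^i}\leq2^{-i},\qquad g_{i+1}\geq(1-2^{-i-2})g_i .
\]
The sets $C_i$ increase and exhaust $X$. So the $g_i$ converge smoothly on compact sets to a tensor $g$ on $X$, with $g\geq\frac12g_i$ on $C_i$. Thus $g$ is a Riemannian metric, and it is Einstein. A path from $o$ that leaves every compact set must leave the $g_i$-ball of radius $i$, so its $g$-length is at least $i/2$ for every $i$. Hence $g$ is complete.
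\end{proof}

Condition (ii) holds, for example, for every Stein manifold of complex dimension at least two, and for the total space of every vector bundle of rank at least two over a closed manifold.

\begin{remark}\label{higher}
The restriction on the dimension in (i) enters only through Lemma \ref{embed}, since there are no compact right-angled hyperbolic polytopes in dimension five or more. The proof gives (i) in any dimension $d$ for which $\R^d$ contains closed hypersurfaces admitting hyperbolic metrics with arbitrarily large embedded balls. We do not know whether these exist for $d\geq6$.
\end{remark}

\end{document}
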